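\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\def\sC{{\sf C}}
\def\tsC{\widetilde{\sf C}}
\def\hsC{\widehat{\sf C}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\cH{{\cal H}}
\def\cP{{\cal P}}
\def\Var{{\rm Var}}
\def\one{{\bf 1}}
\def\sT{{\sf T}}
\def\oW{\overline W}
\def\eps{\varepsilon}

\title{Finding Hidden Cliques below $\sqrt{N/e}$:\\ Faster Algorithms and Matching Barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A clique on at least $\kappa\sqrt N$ vertices is planted in the random graph $G(N,1/2)$. We study how the time needed to find it depends on the constant $\kappa$. Deshpande and Montanari reach $\kappa>1/\sqrt e$ in nearly linear time. For small $\kappa$, the best known time exponent is $\log_2(1/\kappa)+O(1)$, and its leading term comes from the method of Alon, Krivelevich and Sudakov.

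We lower this exponent to $(15/16+o(1))\log_2(1/\kappa)$, and we improve the best known constant $\kappa$ at every time exponent from $9/4$ on. In time $N^{2+o(1)}$ we improve the Deshpande--Montanari threshold for every pair of subgaussian edge laws. For cliques this gives $\kappa>1/\sqrt{2e}$, which also follows by combining two recent results.

We then prove barriers for low-degree polynomials that are charged for evaluating their subgraph counts. Given the recently announced exact exponents of matrix multiplication, the barriers match both $15/16$ and $1/\sqrt{2e}$.
\end{abstract}

\section{Introduction}

A basic task in the analysis of network data is to find a small group of objects whose interactions stand out from noise. In the standard model, a set $\sC\subseteq[N]$ of size $k$ is drawn uniformly at random, and we observe a symmetric matrix $W$ with zero diagonal. Given $\sC$, the entries $(W_{ij})_{i<j}$ are independent, with law $Q_1$ if $i,j\in\sC$ and law $Q_0$ otherwise. The \emph{hidden set problem} is to recover $\sC$. Until Section~\ref{sec:alg} we take $Q_1=\delta_{+1}$ and $Q_0$ uniform on $\{\pm1\}$. This is the \emph{hidden clique problem}.

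Polynomial-time algorithms are known only for $k\ge\kappa\sqrt N$, with $\kappa>0$ constant. Alon, Krivelevich and Sudakov \cite{AKS} gave a spectral algorithm for large $\kappa$. They also observed that passing to the common neighborhood of $s$ clique vertices multiplies $\kappa^2$ by $2^s$. About $N^{s/2}$ guesses suffice to hit $s$ such vertices, so this leads to the time exponent $\log_2(1/\kappa)+O(1)$. Among fast algorithms, Dekel, Gurel-Gurevich and Peres \cite{DGP} reached $\kappa=1.261$ in time $O(N^2)$. Deshpande and Montanari \cite{DM} reached every $\kappa>1/\sqrt e$ in time $O(N^2\log N)$, and asked whether this is the limit of nearly linear time.

The best known tradeoff is due to Kunisky and Mao \cite{KM}. Let $\omega(a,b,c)$ be the exponent of multiplying an $N^a\times N^b$ matrix by an $N^b\times N^c$ matrix, and put $\omega(\beta)=\omega(1,\beta,1)$ and $\omega=\omega(1)$. By treating all guesses with rectangular matrix products, they obtain
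\begin{equation}\label{eq:KM}
\text{time } N^{\omega(s/2)+o(1)}\quad\text{for}\quad \kappa>(2^se)^{-1/2},\qquad s=0,1,2,\dots
\end{equation}
Shortly afterwards Uzna\'nski \cite[Corollary 1.2]{Uzn}, extending the bound $\omega\le9/4$ of \cite{OpenA}, proved
\begin{equation}\label{eq:Uzn}
\omega(\beta)=2\quad(0\le\beta\le\tfrac12),\qquad\quad \omega(\beta)\le1+\beta+\frac1{4\beta}\quad(\beta\ge\tfrac12);
\end{equation}
see also \cite{ABZ}. Inserting \eqref{eq:Uzn} in \eqref{eq:KM} gives $\kappa>1/\sqrt{2e}\approx0.429$ in time $N^{2+o(1)}$, and $\kappa>1/\sqrt{4e}\approx0.303$ in time $N^{9/4+o(1)}$. This combination is the benchmark for our results. Since $\omega(s/2)\ge1+s/2$, no advance in matrix multiplication can bring the exponent in \eqref{eq:KM} below $\log_2(1/\kappa)$.

Our first result passes that limit. Define
\begin{equation}\label{eq:theta}
\vartheta=\min_{\beta\ge0}\ \frac{4\,\omega(\beta)}{8+\beta}\,.
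\end{equation}
Taking $\beta=4/7$ in \eqref{eq:Uzn} shows that $\vartheta\le15/16$. The inequality $\vartheta<1$ already follows from \cite{Cop}.

\begin{theorem}\label{thm:clique}
Fix $\kappa>0$ and assume $k\ge\kappa\sqrt N$. In each of the following cases, the hidden clique can be found with high probability in time $N^{\tau+o(1)}$.
\begin{enumerate}
\item[(a)] $\kappa>1/\sqrt{2e}$ and $\tau=2$.
\item[(b)] $\kappa>\kappa_s$ and $\tau=\omega(s/2)$. Here $s\ge2$ is an integer and $\kappa_s$ is a constant strictly smaller than $(2^se)^{-1/2}$. In particular, $\kappa=0.286$ is reached with $\tau=9/4$.
\item[(c)] $\kappa$ is small and $\tau=\vartheta\log_2(1/\kappa)+O(\log\log(1/\kappa))$, where $\vartheta\le15/16$.
\end{enumerate}
\end{theorem}

Parts (b) and (c) are new. To our knowledge, (c) is the first improvement on the leading constant that results from \cite{AKS}. Part (a) equals the benchmark, but we obtain it as a case of a general statement. If $Q_0$ is standardized and $Q_1$ has mean $\lambda$, then time $N^{2+o(1)}$ suffices for
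\[
\lambda\sqrt{1+\lambda^2}\;k\ge(1+\eps)\sqrt{N/e}
\]
(Corollary~\ref{cor:linear}), whereas \cite{DM} requires $\lambda k\ge(1+\eps)\sqrt{N/e}$.

The idea behind (c) is the following. Any algorithm that examines all guesses spends time at least $N^{s/2}$. A matrix product with $N^{s/2}$ entries can have inner dimension $N^{s/8}$ at no further cost in the exponent. This is enough to run over all $g$-tuples of vertices, with $g\approx s/8$. We can therefore count dense graphs on $g$ vertices in every common neighborhood at once. Dense graphs multiply the squared signal by about $2^{g/2}$ per vertex, which is worth $g/2$ further guessed vertices. The choice $g\approx s/7$ costs slightly more and is better.

It is natural to ask whether other subgraph counts would do better still. We answer this in a low-degree model that accounts for running time. For a set $F$ of pairs, write $W_F=\prod_{ij\in F}W_{ij}$. The \emph{cost} of $F$ is the time exponent needed to sum the monomials of that shape by successive matrix products, where a vertex with a small label ranges over a correspondingly small set (Definition~\ref{def:cost}). Let $\cP_N(\tau,K)$ be the linear span of all $W_F$ with $|F|\le K\log N$ and cost at most $\tau$. Let $\P$ be the law of $W$, and $\Q$ its law when no clique is planted. Polynomials $f=f_N$ \emph{strongly separate} these laws if $\sqrt{\Var_\P f+\Var_\Q f}=o(|\E_\P f-\E_\Q f|)$ and the two means differ.

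\begin{theorem}\label{thm:barrier}
There is an absolute constant $c$ with the following property. Fix $\tau\ge2$ and $K,\kappa>0$, and assume $k\le\kappa\sqrt N$. No sequence $f_N\in\cP_N(\tau,K)$ strongly separates $\P$ and $\Q$ if either
\begin{enumerate}
\item[(a)] $\tau<\omega$ and $\kappa<1/\sqrt{2e}$, or
\item[(b)] $\kappa\le2^{-\tau/\vartheta-c\sqrt\tau}$.
\end{enumerate}
\end{theorem}

Part (b) matches Theorem~\ref{thm:clique}(c) to leading order, whatever the function $\omega(\beta)$ is. Part (a) matches Theorem~\ref{thm:clique}(a) if $\omega>2$. If instead $\omega=2$, then Theorem~\ref{thm:clique}(b) reaches $0.286$ in nearly linear time. Lower bounds matching \eqref{eq:Uzn} have been announced in \cite{OpenB,VW}, as reported in \cite{Lee}. They would give $\omega=9/4$ and $\vartheta=15/16$. None of our proofs uses them.

Theorem~\ref{thm:barrier} concerns a restricted model, as does the bound for local algorithms in \cite{DM}. Our algorithm draws its signal from monomials of the permitted cost, but it also uses thresholding and a cleaning step. We do not prove that $1/\sqrt{2e}$ is the threshold for all nearly linear time algorithms. Nor do we pass $1/\sqrt e$ in time $N^2(\log N)^{O(1)}$.

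\vspace{0.2cm}
In summary:
\begin{enumerate}
\item We give one algorithm for the hidden set problem whose threshold is read off from the generating function of a family of graphs.
\item We construct three such families. They improve the threshold of \cite{DM} and the tradeoff of \cite{KM}.
\item We prove barriers that match the algorithm at both ends of the tradeoff.
\end{enumerate}
Section~\ref{sec:alg} presents the algorithm, and Section~\ref{sec:algproof} contains its analysis. Section~\ref{sec:barrier} derives Theorem~\ref{thm:barrier} from two counting lemmas, which are proved in Section~\ref{sec:count}.

\subsection{Further related work}

The closest work is \cite{KM}. It combines signed subgraph counts, color-coding \cite{AYZ} and guessed vertices, and it also counts series-parallel graphs, without guesses, to reach $\kappa>0.332$ in time $N^{\omega+o(1)}$. We use all of these ingredients. Color-coded counts were used for statistical estimation in \cite{HS}. Writing a clique count as a matrix product goes back to \cite{NP,EG}. Our cleaning step is adapted from \cite{AKS,DM}. For weak entrywise signal, the threshold of \cite{DM} is studied in \cite{HWX,SW}. Our gain $\sqrt{1+\lambda^2}$ disappears in that regime.

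Cost measures based on contraction with fast matrix multiplication appear in \cite{Dorn,AKK}. Low-degree bounds for hidden cliques in sublinear time are proved in \cite{MVW}. Conditioning the planted law in a low-degree calculation is a known device, see e.g.\ \cite{COG}.

\subsection{Notations}

We write $\one_B$ for the indicator vector of a set $B$, and $\|\cdot\|$ for the Euclidean and operator norms. The abbreviation w.h.p.\ means with probability tending to one as $N\to\infty$. Implicit constants may depend on the fixed parameters, except in Theorem~\ref{thm:clique}(c), its proof, and Section~\ref{sec:countB}, where they are absolute.

Time counts arithmetic operations and comparisons, and $N^{\tau+o(1)}$ means $O(N^{\tau+\eta})$ for every $\eta>0$. We use the standard facts \cite{LR} that $\omega(a,b,c)$ is symmetric, nondecreasing, continuous, convex and homogeneous of degree one, and that
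\[
a+b\le\omega(a,b,c),\qquad \omega(a+d,b,c)\le d+\omega(a,b,c).
\]
In particular the minimum in \eqref{eq:theta} is attained at some $\beta>0$, and $\vartheta\ge8/9$.

\section{Pinned patterns: Algorithm and analysis}\label{sec:alg}

\subsection{Definitions}

The laws $Q_0,Q_1$ do not depend on $N$, and we assume:
\begin{enumerate}
\item[I.] $Q_0$ has mean $0$ and variance $1$, and $Q_1$ has mean $\lambda>0$.
\item[II.] Under either law, $\E e^{y(X-\E X)}\le e^{\rho y^2/2}$ for all real $y$.
\end{enumerate}
The algorithm knows $k$, $\lambda$ and $\rho$. For cliques, $\lambda=1$. Throughout, $k\ge\kappa\sqrt N$ and $p=k/N$.

Fix an integer $s\ge1$ and let $P=\{1,\dots,\lceil\sqrt N\log N\rceil\}$. A \emph{guess} is a tuple $V\in P^s$. There are $N^{s/2+o(1)}$ guesses. Let $V_*$ list the $s$ smallest elements of $\sC$ in increasing order.

\begin{definition}
A \emph{pattern} $H$ of order $\ell$ consists of a connected graph on $[\ell]$, a distinguished vertex of $[\ell]$ called the \emph{head}, and any set of edges between $[\ell]$ and $s$ further numbered vertices called \emph{pins}. We write $e(H)$ for its total number of edges. Given a list $J=(I_1,\dots,I_\ell)$ of disjoint subsets of $[N]\setminus P$, its \emph{count} is the array
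\[
Y_{H,J}(j,V)=\sum_\phi\ \prod_{ab\text{ edge of }H}W_{\phi(a)\phi(b)}\,.
\]
The sum is over maps $\phi$ that send each $a\in[\ell]$ into $I_a$, the head to $j$, and the pins to $V$.
\end{definition}

\begin{definition}
A \emph{family} $\cH$ specifies a set $\cH_\ell$ of patterns of each order $\ell$. Put
\[
h_\ell=\frac1{\ell!}\sum_{H\in\cH_\ell}\lambda^{2e(H)}.
\]
The \emph{radius} $x_\cH$ is the radius of convergence of $\sum_\ell h_\ell x^\ell$. The family has \emph{exponent} $\tau$ if, uniformly over $\ell\le\log\log N$, one can list $\cH_\ell$ and compute any one array $Y_{H,J}$ in time $N^{\tau+o(1)}$.
\end{definition}

\subsection{Scores}

Assume $\kappa^2>x_\cH$. Let $\ell\le\log\log N$ maximize $h_\ell\kappa^{2\ell}$. This maximum tends to infinity with $N$, and $2^{O(\ell^2)}=N^{o(1)}$.

Split $[N]\setminus P$ into $\ell^2+1$ blocks of equal size $n$, leaving out at most $\ell^2$ vertices. For a vertex $i$ in a block and a guess $V$, define the \emph{score}
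\begin{equation}\label{eq:score}
z_i(V)=\frac1{\Sigma\,p^\ell}\sum_J\sum_{H\in\cH_\ell}\lambda^{e(H)+1}\sum_jW_{ij}\,Y_{H,J}(j,V),\qquad
\Sigma=\binom{\ell^2}{\ell}n^\ell\,\lambda^2\,\ell!\,h_\ell\,.
\end{equation}
Here $J$ ranges over the increasing lists of $\ell$ blocks that avoid the block of $i$. Vertices outside the blocks get score zero. Let $\tsC(V)=\{i:z_i(V)\ge1/2\}$.

\begin{lemma}\label{lem:score}
W.h.p.\ $V_*\in P^s$, $|\sC\setminus\tsC(V_*)|=o(k)$ and $|\tsC(V_*)\setminus\sC|=o(N)$.
\end{lemma}

\subsection{Three families}

We want a small radius at a given exponent. The first family consists of trees, and it reproduces \eqref{eq:KM} for cliques. The second replaces tree edges by series-parallel networks that do not touch the pins, so that they can be evaluated once for all guesses. The third attaches dense graphs that do touch the pins.

\begin{lemma}\label{lem:families}
There are families with the following parameters.
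\begin{enumerate}
\item[(a)] For any $\lambda$ and $s$: exponent $\omega(s/2)$ and radius $1/(e\lambda^2(1+\lambda^2)^s)$.
\item[(b)] For $\lambda=1$ and $s\ge2$: exponent $\omega(s/2)$ and radius $\kappa_s^2<1/(2^se)$, with $\kappa_2<0.286$.
\item[(c)] For $\lambda=1$, integers $a\ge1$ and $g\ge2$, and $s=4a-2$: exponent $\max\{\omega(s/2),\omega(a,g,a)\}$ and radius at most $g\,2^{1-s-g/2}$.
\end{enumerate}
\end{lemma}

\subsection{The whole algorithm and general result}

Let $\oW$ be obtained from $W$ by zeroing the entries larger than $\bar\rho$ in absolute value. The constant $\bar\rho=\bar\rho(\lambda,\rho)$ is chosen so that this changes the mean of each law by at most $\lambda/8$.

\begin{center}
\fbox{\parbox{0.93\textwidth}{\textbf{Algorithm 1.}
\begin{enumerate}
\item For every guess $V$, compute the scores \eqref{eq:score} and the set $\tsC(V)$.
\item Draw $\xi$ uniformly from $[N^2]^N$. For every $V$, compute $y=(\Pi W\Pi)^{\lceil\log N\rceil}\xi$, where $\Pi$ is the coordinate projection onto $\tsC(V)$.
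\item Let $B(V)$ index the $k$ largest values $|y_i|$. Let $\hsC(V)$ index the $k$ largest entries of $\oW\one_{B(V)}$. Break ties arbitrarily.
\item Among the sets $\hsC=\hsC(V)$, return one that maximizes $\one_{\hsC}^\sT\oW\one_{\hsC}$.
\end{enumerate}}}
\end{center}

\begin{lemma}\label{lem:clean}
Let $\tsC$ be a set, possibly depending on $W$ and $\sC$ but not on $\xi$, such that w.h.p.\ $|\sC\setminus\tsC|=o(k)$ and $|\tsC\setminus\sC|=o(N)$. Then steps 2 and 3, applied to $\tsC$, w.h.p.\ produce $\sC$. Moreover, w.h.p.\ $\sC$ is the unique maximizer of $\one_B^\sT\oW\one_B$ over all sets $B$ of size $k$.
\end{lemma}

\begin{theorem}\label{thm:general}
Assume I and II. Let $\cH$ be a family with $s$ pins and exponent $\tau$, and let $k\ge\kappa\sqrt N$ with $\kappa^2>x_\cH$. Then Algorithm 1 w.h.p.\ returns $\sC$, and it runs in time $N^{\max\{\tau,\,\omega(s/2)\}+o(1)}$.
\end{theorem}

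\begin{corollary}\label{cor:linear}
Assume I and II, and fix $\eps>0$. If $\lambda\sqrt{1+\lambda^2}\,k\ge(1+\eps)\sqrt{N/e}$, then $\sC$ can be found w.h.p.\ in time $N^{2+o(1)}$.
\end{corollary}

\section{Proof of Theorems \ref{thm:general} and \ref{thm:clique}}\label{sec:algproof}

We first deduce the theorems from the lemmas. By Lemmas~\ref{lem:score} and~\ref{lem:clean}, w.h.p.\ $\hsC(V_*)=\sC$ and step 4 selects this set. For the running time, store the vectors belonging to the different guesses as the columns of an $N\times|P|^s$ matrix. Step 1 requires $2^{O(\ell^2)}$ arrays $Y_{H,J}$. The rest of the algorithm consists of $N^{o(1)}$ multiplications of such a matrix by $W$ or $\oW$, together with entrywise operations and sorting within columns. Each of these takes time $N^{\omega(s/2)+o(1)}$. This proves Theorem~\ref{thm:general}.

Corollary~\ref{cor:linear} follows from Lemma~\ref{lem:families}(a) with $s=1$, since $\omega(1/2)=2$. It contains Theorem~\ref{thm:clique}(a). Theorem~\ref{thm:clique}(b) follows from Lemma~\ref{lem:families}(b).

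For Theorem~\ref{thm:clique}(c), let $\beta$ attain the minimum in \eqref{eq:theta}, and apply Lemma~\ref{lem:families}(c) with $g=\lfloor\beta a\rfloor$. Then
\[
\log_2(1/x_\cH)\ge\frac{8+\beta}2\,a-\log_2a-O(1).
\]
Hence $\kappa^2>x_\cH$ for some integer $a=\frac4{8+\beta}\log_2(1/\kappa)+O(\log\log(1/\kappa))$. We have $\omega(a,g,a)\le a\,\omega(\beta)$ and $\omega(s/2)\le2+s/2=2a+1$. The exponent is therefore at most
\[
a\,\omega(\beta)+1=\vartheta\log_2(1/\kappa)+O(\log\log(1/\kappa)).\tag*{$\square$}
\]

\subsection{Proof of Lemma \ref{lem:score}}

The hypergeometric variable $|\sC\cap P|$ has mean at least $\kappa\log N$ and variance at most its mean. So $V_*\in P^s$ w.h.p. Condition on a value of $V_*$ in $P^s$. The rest of $\sC$ is then a uniform $(k-s)$-subset of the vertices after the last entry of $V_*$. In particular, the expected number of elements of $\sC$ outside the blocks is $o(k)$.

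Fix $i$ in a block, and condition also on $\chi=\one\{i\in\sC\}$. Any given $j\le2\ell$ block vertices other than $i$ all lie in $\sC$ with probability
\[
\pi_j=p^j\big(1+O(\ell^2/k+\ell|P|/N)\big)=(1+o(1))\,p^j.
\]
Expanding \eqref{eq:score} gives
\[
z_i(V_*)=\frac1{\Sigma p^\ell}\sum_F\lambda^{|F|}W_F,\qquad \sum_F\lambda^{2|F|}=\Sigma .
\]
Each $F$ is an embedded pattern together with the edge from its head to $i$. It determines $J$, $H$ and $\phi$, so these edge sets are distinct. Let $U=\phi([\ell])$. Then $F$ is connected on $U$, every edge of $F$ meets $U$, and $|F|=O(\ell^2)$. Since $\binom{\ell^2}{\ell}\ell!\ge\ell^{2\ell}/2$ and $(\ell^2n/N)^\ell\ge1/2-o(1)$, for large $N$ we have
\begin{equation}\label{eq:Sigma}
\Sigma\ge\lambda^2h_\ell N^\ell/5\ge2^{-O(\ell)}N^\ell,\qquad \Sigma p^{2\ell}\ge\lambda^2h_\ell\kappa^{2\ell}/5\to\infty .
\end{equation}
Also $\E W_F=\chi\lambda^{|F|}\pi_\ell$, so $\E z_i=\chi(1+o(1))$.

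For the second moment, consider a pair $F,F'$ and let $m=|U\cap U'|$.

\emph{Pairs with $m=0$.} The edge sets are disjoint, so $\E W_FW_{F'}=\chi\lambda^{|F|+|F'|}\pi_{2\ell}$. These pairs contribute at most $\chi(1+o(1))$ to $\E z_i^2$.

\emph{Pairs with $m\ge1$ and $F\ne F'$.} Some vertex of $U\cap U'$ meets an edge of $F\triangle F'$. Otherwise $U\cap U'$ would be closed under taking neighbors within $U$ in $F$, and within $U'$ in $F'$. Connectivity would then give $U=U'$ and $F=F'$. Every vertex of $U\triangle U'$ also meets $F\triangle F'$. Given $\sC$, the mean of $W_FW_{F'}$ is at most $2^{O(\ell^2)}$, and it vanishes unless all edges of $F\triangle F'$ lie inside $\sC$. Hence
\[
\E W_FW_{F'}\le2^{O(\ell^2)}p^{2(\ell-m)+1}.
\]
There are at most $2^{O(\ell^2)}N^{2\ell-m}$ such pairs. By \eqref{eq:Sigma} and $Np^2\ge\kappa^2$, they contribute at most
\begin{equation}\label{eq:overlap}
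2^{O(\ell^2)}N^{-m}p^{1-2m}=2^{O(\ell^2)}(Np^2)^{1-m}/k\le N^{-1/2+o(1)}.
\end{equation}

\emph{Pairs with $F=F'$.} If $U\cap\sC=\emptyset$, every edge of $F$ has law $Q_0$. Thus $\E W_F^2\le1+2^{O(\ell^2)}p$. These pairs contribute at most $1/(\Sigma p^{2\ell})$ plus a term of the form \eqref{eq:overlap} with $m=\ell$.

Altogether $\E(z_i-\chi)^2=o(1)$, uniformly in $i$ and in the conditioning. So $i$ is misclassified with conditional probability $o(1)$, for either value of $\chi$. Markov's inequality completes the proof.\qed

\subsection{Proof of Lemma \ref{lem:families}}

All three families can be listed in time $2^{O(\ell^2)}$.

\paragraph{(a) Trees.} Take all trees on $[\ell]$, with any head and any pin edges. By Cayley's formula,
\[
h_\ell=\frac{\ell^{\ell-1}}{\ell!}\,\lambda^{2(\ell-1)}(1+\lambda^2)^{s\ell},
\]
which gives the radius. Evaluate the count from the leaves to the head. The array at a vertex is the entrywise product of its pin-edge factors and, for each child, the product of a submatrix of $W$ with the array of that child. This uses $\ell-1$ matrix products, each of exponent $\omega(1,1,s/2)=\omega(s/2)$.

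\paragraph{(b) Linked trees.} A \emph{network} is a simple two-terminal series-parallel graph in which each non-terminal vertex carries a pendant rooted tree. A \emph{link} is a network that is not a series composition. Let $R$, $S$ and $L$ be the exponential generating functions of rooted trees, series networks and links, where terminals are not counted. The usual unique decomposition of networks (see \cite{BGKN}) gives
\begin{equation}\label{eq:networks}
R=xe^R,\qquad S=RL(S+L),\qquad S+L=2e^S-1.
\end{equation}
Indeed, a series network consists of a first link, a junction vertex with its tree, and an arbitrary network. A network is a nonempty parallel composition of series networks and at most one edge.

A \emph{linked tree} consists of a head, a pendant tree rooted at the head, any set of pin edges at the head, and a set of branches. A branch is a link from the head to the head of a smaller linked tree that has at least one pin edge. No other pin edges are present.

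The pattern determines this decomposition. To see this, consider the graph on $[\ell]$. A link without its pendant trees is an edge or is $2$-connected, so it is a block of this graph. The branches correspond to the blocks at the head that lead to a pin edge. The second terminal of such a block is its unique other vertex through which pin edges are reached. Hence $T=\sum_\ell h_\ell x^\ell$ satisfies
\begin{equation}\label{eq:T}
T=2^sR\,\exp\big(L(T-R)\big).
\end{equation}

A pendant tree evaluates to a vector, and a network to a matrix indexed by its terminals. Series composition is a matrix product and parallel composition is an entrywise product. None of this depends on the guess, so it takes time $N^{\omega+o(1)}$. We then proceed as in (a), with link matrices in place of $W$. Since $s\ge2$, the exponent is $\omega(s/2)$.

Suppose that $T(x)<\infty$ for some $x>0$. All coefficients are nonnegative, so $R,S,L$ are also finite at $x$. Put $u=RL$. By \eqref{eq:networks},
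\begin{equation}\label{eq:iterate}
u<1,\qquad S=\frac{RL^2}{1-RL},\qquad L\ge1+S+S^2 .
\end{equation}
By \eqref{eq:T}, $2^sue^{-u}=LTe^{-LT}\le1/e$. Thus $u\le u_s$, where $u_s\in(0,1)$ solves $2^su_se^{1-u_s}=1$. On the other hand $u\ge R(1+R)$, and $R=u_s$ at $x=1/(2^se)$. By continuity of $R$, the series $T$ diverges at some smaller $x$. So $\kappa_s^2<1/(2^se)$.

For $s=2$ we have $u_2<0.102$. Suppose that $T$ converges at $x=0.0817$, where $R\ge0.0893$. Starting from $L\ge1$, three applications of \eqref{eq:iterate} give $L\ge1.107$, $L\ge1.135$ and $L\ge1.144$. Then $u>0.102$, a contradiction. Hence $\kappa_2^2\le0.0817<0.286^2$.

\paragraph{(c) Combs.} Let $\ell=m(g+1)$ with $m\ge2$. A \emph{comb} consists of a path $u_1\cdots u_m$ with head $u_1$, and disjoint sets $G_1,\dots,G_m$ of $g$ further vertices each. Every vertex of $G_j$ is joined to $u_j$. The edges inside each $G_j$ are arbitrary, and so are all pin edges.

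In the graph on $[\ell]$, the vertices $u_j$ are exactly those of degree greater than $g$. So the pattern determines the path and the sets, and
\[
h_{m(g+1)}=\Big(2^{s(g+1)+\binom g2}\big/g!\Big)^m .
\]
The bound on the radius follows from $g!\le g^{g+1}$ and $\binom g2\ge(g+1)(g/2-1)$.

To evaluate a comb, we first sum over the images of $G_j$, for all images $u$ of $u_j$ and all guesses $V$. Write $V=(V',V'')$, with $2a-2$ and $2a$ entries respectively. Let $\gamma$ denote the $g$-tuple of images of $G_j$. The product over the edges meeting $G_j$ factors as
\[
M_1\big((u,V'),\gamma\big)\;M_2(\gamma,V''),
\]
where $M_2$ collects the edges to $V''$ and $M_1$ collects the others. The sum over $\gamma$ is therefore an entry of $M_1M_2$. The matrix $M_1$ has at most $N|P|^{2a-2}=N^{a+o(1)}$ rows, $M_2$ has $|P|^{2a}=N^{a+o(1)}$ columns, and the inner dimension is at most $N^g$. Forming and multiplying them takes time $N^{\omega(a,g,a)+o(1)}$. We then evaluate the path as in (a), with this array as an extra entrywise factor at $u_j$.\qed

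\subsection{Proof of Lemma \ref{lem:clean}}

Let $Z=W-\E[W\mid\sC]$. W.h.p.\ $|\tsC|\le m=\min\{N,k+\lceil\eta N\rceil\}$ for a deterministic sequence $\eta\to0$. Since $N\le k^2/\kappa^2$, we have $m\log(eN/m)=o(k^2)$. Lemma~\ref{lem:norm} holds for all sets of size at most $m$ at once, so w.h.p.\ $\|\Pi Z\Pi\|=o(k)$. Therefore
\[
\big\|\Pi W\Pi-\lambda\one_\sC\one_\sC^\sT\big\|=o(k).
\]
By Weyl's inequality and the Davis--Kahan theorem \cite{DK}, $\Pi W\Pi$ has one eigenvalue $(1+o(1))\lambda k$, with a unit eigenvector $v$ satisfying $\|v-\one_\sC/\sqrt k\|=o(1)$. All its other eigenvalues are $o(k)$.

Some coordinate of $v$ is at least $N^{-1/2}$ in absolute value. Conditioning on the other coordinates of $\xi$ shows that $|\langle\xi,v\rangle|\le1$ has probability at most $(2\sqrt N+1)/N^2$. Also $\|\xi\|\le N^{5/2}$. Each iteration shrinks the component orthogonal to $v$ by a relative factor $o(1)$. So w.h.p.\ $\hat y=\pm y/\|y\|$ is within $o(1)$ of $\one_\sC/\sqrt k$, for one choice of sign.

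Pair each $i\in B\setminus\sC$ with a distinct $j\in\sC\setminus B$. Since $|\hat y_i|\ge|\hat y_j|$, one of these two coordinates of $\hat y-\one_\sC/\sqrt k$ has absolute value at least $1/(2\sqrt k)$. Hence $|B\triangle\sC|=o(k)$, and every entry of $\oW(\one_B-\one_\sC)$ is $o(k)$. By Hoeffding's inequality and a union bound, w.h.p.\ the entries of $\oW\one_\sC$ are at least $3\lambda k/4$ on $\sC$ and at most $\lambda k/4$ elsewhere. Thus step 3 produces $\sC$.

Finally, let $B$ be any fixed set with $|B|=k$ and $|B\setminus\sC|=j\ge1$. Put $q=\binom k2-\binom{k-j}2\ge j(k-1)/2$. Then $\frac12(\one_\sC^\sT\oW\one_\sC-\one_B^\sT\oW\one_B)$ is a sum of $2q$ independent bounded terms, and its mean is at least $3\lambda q/4$. It is nonpositive with probability $e^{-\Omega(jk)}$. There are at most $N^{2j}$ such sets $B$, so a union bound proves the last claim.\qed

\section{The barrier: Model and proof of Theorem \ref{thm:barrier}}\label{sec:barrier}

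We return to the hidden clique problem. We regard a set $F$ of pairs as a graph without isolated vertices, and write $v(F)$ for its number of vertices.

An algorithm may save time by letting some vertices range over a short initial segment of $[N]$, as our pins do. To produce the monomial $W_F$, each vertex $i$ of $F$ must range at least over $[i]$. We therefore give $i$ the weight $w(i)=\log i/\log N$, and extend $w$ additively to sets.

\begin{definition}\label{def:cost}
A \emph{contraction tree} of $F$ is a rooted binary tree whose leaves are the edges of $F$. For a node $t$, let $\partial t$ be the set of vertices that meet both an edge below $t$ and an edge not below $t$. A vertex is \emph{eliminated} at the lowest node that has all its edges below it, and $E_t$ is the set of vertices eliminated at $t$. If $t$ has children $t_1,t_2$, put
\[
A=\partial t_1\setminus\partial t_2,\qquad B=\partial t_2\setminus\partial t_1,\qquad D=(\partial t_1\cap\partial t_2)\setminus E_t,
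\]
so that $\partial t=A\cup B\cup D$. The cost of $t$ is $w(D)+\omega\big(w(A),w(E_t),w(B)\big)$, and leaves have cost $2$. The \emph{cost} of $F$ is the minimum over contraction trees of the largest cost of a node.
\end{definition}

The node $t$ holds an array indexed by $\partial t$. It is computed from the arrays of its children by one matrix product for each value of the indices in $D$. The evaluations in the proof of Lemma~\ref{lem:families} are of this kind. The model is generous in that arbitrarily many shapes may be combined free of charge.

Fix $\delta\in(0,1/2)$. Call a vertex $i$ \emph{negligible} if $i\le N^{1/2-\delta}$, \emph{heavy} if $i>N^{1-\delta}$, and \emph{light} otherwise. For $x>0$ define
\[
\Psi_N=\sum_F(x/N)^{v(F)},
\]
where $F$ ranges over the nonempty graphs with at most $K\log N$ edges, cost at most $\tau$, and no negligible vertex.

\begin{lemma}\label{lem:A}
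If $(1-2\delta)\omega>\tau$ and $x<1/(2e)$, then $\Psi_N$ is bounded as $N\to\infty$.
\end{lemma}

\begin{lemma}\label{lem:B}
There is an absolute constant $c_1$ such that, if $\tau\ge6$, $\delta=1/\tau$ and $x<2^{-2\tau/\vartheta-c_1\sqrt\tau}$, then $\Psi_N$ is bounded as $N\to\infty$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
In either case we can choose $\delta$ and $x>\kappa^2$ so that $\Psi_N$ is bounded. In case (b), if $\tau<6$, we first replace $\tau$ by $6$ and enlarge $c$.

Let $\cal E$ be the event that $\sC$ contains no negligible vertex. Then $\P({\cal E})\ge1-\kappa N^{-\delta}$. The mean $\E_\P[W_F\mid{\cal E}]$ is the conditional probability that all vertices of $F$ lie in $\sC$. It vanishes if $F$ has a negligible vertex. Otherwise, for large $N$, it is at most $(k/(N-\sqrt N))^{v(F)}\le(x/N)^{v(F)/2}$. The monomials $W_F$ are orthonormal under $\Q$. So for $f\in\cP_N(\tau,K)$, the Cauchy--Schwarz inequality gives
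\[
\big|\E_\P[f\mid{\cal E}]-\E_\Q f\big|^2\le\Psi_N\,\Var_\Q f,\qquad
\big|\E_\P[f\mid{\cal E}]-\E_\P f\big|^2\le\Var_\P f\,/\,\P({\cal E}).
\]
Hence $|\E_\P f-\E_\Q f|=O(\sqrt{\Var_\P f+\Var_\Q f})$.
\end{proof}

\section{Proof of Lemmas \ref{lem:A} and \ref{lem:B}}\label{sec:count}

\subsection{Proof of Lemma \ref{lem:A}}

We first show that a graph of small cost has a simple structure.

\begin{lemma}\label{lem:structure}
Let $F$ have no negligible vertex and cost at most $\tau<(1-2\delta)\omega$.
\begin{enumerate}
\item[(i)] The heavy vertices induce a forest.
\item[(ii)] For a component $T$ of this forest and a light vertex $a$, let $T_a$ be the smallest subtree containing all neighbors of $a$ in $T$. If $a\ne b$, then $T_a\cap T_b$ contains no path with three edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Keep $F$ and its weights fixed, and let $n\to\infty$ be a new parameter. Let each vertex $u$ range over $\lceil n^{w(u)}\rceil$ values, and put an arbitrary matrix on each edge. Let $\Phi$ be the sum, over all assignments of values, of the product of the corresponding entries. The contraction tree computes $\Phi$ with $n^{\tau+o(1)}$ operations. Ranges can be shortened by setting entries to zero.

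Let $m=\lfloor n^{1/2-\delta}\rfloor$. If (i) or (ii) fails, we specialize $\Phi$ to ${\rm tr}(M_1M_2M_3)$, for arbitrary $m^2\times m^2$ matrices $M_1,M_2,M_3$. The partial derivatives of this trace with respect to $M_3$ are the entries of $M_1M_2$. By \cite{BS}, all partial derivatives of a polynomial can be computed at a constant multiple of its cost. So $(1-2\delta)\omega\le\tau$, a contradiction. In both specializations, vertices not mentioned take a single value and edges not mentioned carry all-ones matrices.

If there is a cycle of heavy vertices, let each of them range over $m^2$ values. Put $M_1,M_2,M_3$ on three of its edges and the identity on the others.

If $T_a\cap T_b$ contains a path $u_0u_1u_2u_3$, let $T^-$ be the component of $u_0$ in $T-u_0u_1$, and $T^+$ the component of $u_3$ in $T-u_2u_3$. By minimality of $T_a$ and $T_b$, each of $T^\pm$ contains a neighbor of $a$ and a neighbor of $b$. Let $a,b$ range over $[m]$, and let $u_1,u_2$ and the vertices of $T^\pm$ range over $[m]^2$. Put $M_1,M_2,M_3$ on the path and the identity on the edges of $T^\pm$. On one edge from $a$ to each of $T^\pm$, put the indicator that the first coordinate equals the value of $a$. Do the same for $b$ with the second coordinate. These constraints force $u_0$ and $u_3$ to have the same value, so $\Phi$ is the trace.
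\end{proof}

This proof uses only that $\Phi$ has arithmetic circuits of size $n^{\tau+o(1)}$. Theorem~\ref{thm:barrier}(a) therefore remains true if the sums may be evaluated by arbitrary circuits.

Put $d=K\log N$. Let $g_{v,r}$ count the graphs on $v$ labeled heavy vertices and $r$ labeled light vertices that satisfy (i) and (ii), have at most $d$ edges, and have no isolated vertex. There are at most $N^{1-\delta}$ light vertices, so
\begin{equation}\label{eq:Psi}
\Psi_N\le\sum_{r\ge0}N^{-\delta r}Z_r,\qquad Z_r=\sum_{v\ge0}g_{v,r}\frac{x^v}{v!}\,.
\end{equation}

\paragraph{Many light vertices.} Let $r\ge1$. We have $v+r\le2d$, and there are at most $(v+1)^{v-1}\le e^vv!$ forests on the heavy vertices. The remaining edges form a set of size at most $d$, chosen among at most $r(v+r)$ pairs. The number of such sets is at most $r^d(1+1/r)^{r(v+r)}\le(e^2r)^d$. Since $ex<1/2$, we get $Z_r\le2N^{K(2+\log r)}$. So the terms of \eqref{eq:Psi} with $r>r_0$ have sum $o(1)$, for a constant $r_0=r_0(K,\delta)$.

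\paragraph{Boundedly many light vertices.} It remains to bound each $Z_r$ independently of $N$. Let $t_{v,r}$ count the trees $T$ on $[v]$, together with edges to $r$ light vertices, that satisfy (ii). Splitting the forest into components gives
\[
Z_r\le2^{\binom r2}\exp\Big(\sum_{v\ge1}t_{v,r}\frac{x^v}{v!}\Big).
\]
We show that this series converges. Since $t_{v,0}\le t_{v,1}$, we may assume $r\ge1$.

For each pair $a\ne b$ with $T_a$ and $T_b$ nonempty, choose a vertex of $T$ as follows. If $T_a\cap T_b$ is nonempty, it is a star by (ii), and we choose a center. Otherwise we choose a vertex on the shortest path between $T_a$ and $T_b$. Let $\Omega$ consist of the chosen vertices and one arbitrary vertex, so that $1\le|\Omega|\le r^2$.

Let $T'$ be a subtree all of whose vertices are at distance at least two from $\Omega$. Then $T'$ is adjacent to at most one light vertex. Indeed, suppose it meets both $T_a$ and $T_b$. If these intersect, then $T'$ meets $T_a\cap T_b$, because pairwise intersecting subtrees of a tree have a common vertex. If they are disjoint, then $T'$ contains the path between them. Either case contradicts the choice of $\Omega$.

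Breadth-first search from $\Omega$ gives a spanning forest of $T$, rooted at $\Omega$, in which depth equals distance from $\Omega$. Vertices of depth zero or one have at most $2^r$ possible sets of light neighbors. The subtree below a vertex of depth two is adjacent to at most one light vertex. So the generating function of one tree of this forest is coefficientwise at most
\[
G(x)=2^rx\exp\Big(2^rx\exp\big(rR(2x)\big)\Big),\qquad R(y)=\sum_{j\ge1}\frac{j^{j-1}}{j!}y^j .
\]
The tree $T$ is recovered from the forest by adding $|\Omega|-1$ edges. Therefore
\[
\frac{t_{v,r}}{v!}\le v^{2r^2}\,[x^v]\sum_{j=1}^{r^2}G(x)^j .
\]
The series $R$ has radius $1/e$, so $G$ has radius at least $1/(2e)$. The polynomial factor does not change the radius, and the lemma follows.\qed

\subsection{Proof of Lemma \ref{lem:B}}\label{sec:countB}

Fix a graph $F$ counted by $\Psi_N$ and a contraction tree of cost at most $\tau$. Every vertex has weight at least $1/2-\delta\ge1/3$. Since $w(\partial t)\le\tau$ and $w(E_t)\le\tau$, both sets have at most $3\tau$ elements. Let $n_t$ be the number of heavy vertices in $E_t$. We claim that
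\begin{equation}\label{eq:node}
|\partial t|+n_t/2\le2\tau/\vartheta+O(1).
\end{equation}
This is clear at a leaf. At any other node put $a=w(\partial t)/2$ and $b=w(E_t)$. By symmetry, convexity and homogeneity of $\omega(\cdot,\cdot,\cdot)$, and by \eqref{eq:theta},
\[
\tau\ge\omega\big(w(A)+w(D),\,b,\,w(B)\big)\ge\omega(a,b,a)\ge\vartheta\,(2a+b/4).
\]
Now $2a\ge(1/2-\delta)|\partial t|$ and $b\ge(1-\delta)n_t$. So $(1-2\delta)(|\partial t|+n_t/2)\le2\tau/\vartheta$, which gives \eqref{eq:node}.

To encode $F$ economically, we cut the contraction tree into pieces. Let $m=\lceil\sqrt\tau\rceil$. Going upward from the leaves, cut above a node as soon as it and its descendants not yet cut off eliminate at least $m$ vertices in total. For a piece $Q$ with top node $t$, let $E_Q$ be the set of vertices eliminated in $Q$, and let $\partial Q=\partial t$. The sets $E_Q$ partition the vertices of $F$, and the following hold.
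\begin{enumerate}
\item $|E_Q\setminus E_t|<2m$, and there are at most $v(F)/m+1$ pieces.
\item If $Q'$ hangs directly below $Q$, then $\partial Q'\subseteq E_Q\cup\partial Q$. This follows by iterating $\partial t_1\subseteq E_t\cup\partial t$, which holds for every child $t_1$ of every node $t$.
\item Every edge of $F$ has, for some $Q$, one end in $E_Q$ and the other in $E_Q\cup\partial Q$. To see this, take the lowest node above the edge at which one of its ends is eliminated.
\end{enumerate}

Suppose $F$ has $v_1$ heavy and $v_2$ light vertices, and let $v=v_1+v_2$. Up to isomorphism preserving these two types, $F$ is determined by three items.

The first item is the plane tree of pieces, the sizes $|E_Q|$, and the types of the vertices. There are $2^{O(v)}$ choices.

The second item is each $\partial Q'$, as a subset of the set in property 2. That set has $O(\tau)$ elements. By property 1 there are $2^{O(\tau+\sqrt\tau\,v)}$ choices in total.

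The third item says which of the pairs in property 3 are edges. Each light vertex of $E_Q$ lies in $O(\tau)$ of the pairs belonging to $Q$. If $E_Q$ has $n_Q$ heavy vertices, the number of other pairs belonging to $Q$ is at most
\[
n_Q\big(|\partial Q|+n_Q/2\big)\le n_Q\big(|\partial t|+n_t/2+m\big)\le n_Q\big(2\tau/\vartheta+O(\sqrt\tau)\big),
\]
by property 1 and \eqref{eq:node}.

Hence, for an absolute constant $c_1$, the number of isomorphism classes is at most
\[
2^{c_1\tau}\;2^{(2\tau/\vartheta+c_1\sqrt\tau)v_1}\;2^{c_1\tau v_2}.
\]
Each class has at most $N^{v_1+(1-\delta)v_2}$ copies in $[N]$. It follows that
\[
\Psi_N\le2^{c_1\tau}\sum_{v_1\ge0}\Big(x\,2^{2\tau/\vartheta+c_1\sqrt\tau}\Big)^{v_1}\sum_{v_2\ge0}\Big(x\,2^{c_1\tau}N^{-\delta}\Big)^{v_2},
\]
which is bounded for large $N$.\qed

\appendix
\section{A tool from probability theory}

We include the following standard estimate for completeness.

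\begin{lemma}\label{lem:norm}
Let $Z$ be a symmetric $N\times N$ matrix with zero diagonal, whose entries above the diagonal are independent, centered, and satisfy II. Let $1\le m\le N$. With probability at least $1-2e^{-m}$, every principal submatrix of size at most $m$ has norm at most $8\sqrt{\rho\,m\log(eN/m)}$, up to an absolute constant factor.
\end{lemma}

\begin{proof}
It suffices to consider size exactly $m$. For a unit vector $y$, the variable $y^\sT Zy$ satisfies II with $2\rho$ in place of $\rho$. Hence $\P(|y^\sT Zy|>t)\le2e^{-t^2/4\rho}$. The norm of a symmetric $m\times m$ matrix is at most twice the largest absolute value of its quadratic form on a $1/4$-net of the sphere, and there is such a net with at most $9^m$ points. Take a union bound over the net and over the at most $(eN/m)^m$ submatrices, with $t^2=4\rho\,m\log(9e^2N/m)$.
\end{proof}

\end{document}
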